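\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\lambda}
\newcommand{\lc}{\lambda_{\mathrm{c}}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\hit}{\mathrm{hit}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
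\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Poisson--Dirichlet cycles in the weighted interchange process]
{Poisson--Dirichlet cycles in the weighted interchange process
on the complete graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the interchange process on the complete graph, with or
without reversals, weighted by $\theta^{\#\mathrm{loops}}$. For every
$\theta>0$ and every temperature, the critical one included, we find
the limit law of the rescaled loop lengths. The critical point and the
density of large loops are those of the mean-field random-cluster
model. The large loops follow the Poisson--Dirichlet distribution with
parameter $\theta$, or $\theta/2$ if there are reversals.
\end{abstract}

\maketitle

\section{Introduction}

A product of $\lfloor cn\rfloor$ independent uniform transpositions of
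$n$ objects has cycles of order $n$ when $c>1/2$. Schramm~\cite{schramm}
proved this, and showed that the rescaled cycle sizes converge to the
Poisson--Dirichlet distribution $\PD(1)$.

In statistical physics the same process appears with a weight $\theta$
for each cycle. The case $\theta=2$ is T\'oth's
representation~\cite{toth} of the quantum Heisenberg ferromagnet, and
further spin systems are obtained by replacing some transpositions by
`reversals'~\cite{an,uel}. The large cycles of these models are
conjectured to follow $\PD(\theta)$, or $\PD(\theta/2)$ in the presence
of reversals; see~\cite{guw,uel-univ,bfu}.

Bj\"ornberg~\cite{bj} proved that on the complete graph, for $\theta>1$
and without reversals, large cycles are present at sufficiently low
temperature. Here we determine, for all $\theta>0$, exactly when they
are present and how much space they fill, and we prove the
Poisson--Dirichlet conjecture on the complete graph.

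\subsection{Model and main result}

Let $K_n=(V,E)$ be the complete graph on $V=\{1,\dotsc,n\}$ and let
$\TT=\mathbb{R}/\mathbb{Z}$ be the circle of `times'. Fix $\la>0$ and
$u\in[0,1]$, and put $\beta=\la/n$. Under $\PP_1$, the configuration
$\om$ is a Poisson process of \emph{links} on $E\times\TT$, of rate
$\beta$ on each edge. Each link is independently a \emph{cross} with
probability $u$, and otherwise a \emph{bar} (a reversal).

Cutting the circle $\{x\}\times\TT$ at $z=(x,t)$ produces two
\emph{ends}, $z^-$ below the cut and $z^+$ above it. A link at $(xy,t)$
cuts at its endpoints $z=(x,t)$ and $w=(y,t)$ and rejoins the ends. A
cross joins $z^-$ to $w^+$ and $z^+$ to $w^-$, while a bar joins $z^-$
to $w^-$ and $z^+$ to $w^+$. The resulting closed curves are the
\emph{loops}. Viewed as unions of intervals $\{x\}\times[s,t)$, they
partition $V\times\TT$. With $\ell(\om)$ the number of loops, we define
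for $\theta>0$
\[
\frac{d\PP_\theta}{d\PP_1}(\om)=\frac{\theta^{\ell(\om)}}{Z},
\qquad Z=\EE_1[\theta^\ell].
\]
For $J\subseteq V\times\TT$ write
\[
\mu_t(J)=\tfrac1n\#\{x\in V:(x,t)\in J\},\qquad
|J|=n\int_\TT\mu_t(J)\,dt.
\]
Let $\gamma_1,\gamma_2,\dotsc$ be the loops in order of decreasing
length $|\gamma|$, followed by empty sets. If $u=1$, the loops
correspond to the cycles of the time-ordered product of the
transpositions in $\om$, and $|\gamma|$ is the size of the cycle. This
is the model of~\cite{bj}, with time divided by $\beta$.

Define
\be\label{lc}
\lc=\begin{cases}\theta,&\text{if }0<\theta\leq2,\\[2pt]
2\,\dfrac{\theta-1}{\theta-2}\log(\theta-1),&\text{if }\theta>2.
\end{cases}
\ee
Let $m=m(\la,\theta)$ be $0$ if $\la<\lc$, and otherwise the largest
solution in $[0,1)$ of
\be\label{mf}
e^{-\la m}=\frac{1-m}{1+(\theta-1)m}.
\ee
Then $m>0$ for $\la>\lc$. At $\la=\lc$ we have $m=0$ if $\theta\leq2$,
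and $m=\frac{\theta-2}{\theta-1}$ if $\theta>2$. Finally, let
$\theta^*=\theta$ if $u=1$ and $\theta^*=\theta/2$ if $u<1$. Recall that
$\PD(\theta^*)$ is the law of the decreasing rearrangement of
$(\xi_i\prod_{j<i}(1-\xi_j))_{i\geq1}$, where the $\xi_i$ are independent
with law $\mathrm{Beta}(1,\theta^*)$.

\begin{theorem}\label{main}
Let $\theta>0$, $\la>0$ and $u\in[0,1]$. The following hold under
$\PP_\theta$ as $n\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $(Y_i)_{i\geq1}$ has law $\PD(\theta^*)$, then
\[
\big(|\gamma_1|/n,\,|\gamma_2|/n,\dotsc\big)\longrightarrow
(mY_1,\,mY_2,\dotsc)\quad\text{in distribution}.
\]
Moreover $\max_i\sup_t\big|\mu_t(\gamma_i)-|\gamma_i|/n\big|\to0$ in
probability.
\item The remaining fraction $1-m$ is filled by microscopic loops: the
length $L$ of the loop through a given point satisfies
\[
\lim_{K\to\infty}\liminf_{n\to\infty}\PP_\theta(L\leq K)=1-m.
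\]
\item If $\la<\lc$, there is $C=C(\la,\theta)$ such that, with
probability tending to $1$, no loop visits more than $C\log n$ vertices.
\end{enumerate}
\end{theorem}

By the second assertion of (i), the limit is the same if a loop is
measured by its number of visits to time $0$.

The main theorem of~\cite{bj} gives a cycle of order $n$ when $u=1$ and
$\la>\theta>1$. Theorem~\ref{main} shows that the threshold $\theta$ is
sharp for $\theta\leq2$, and that it is not for $\theta>2$, where
$\lc<\theta$. The quantities $\lc$ and $m$ are the critical point and
the density of the giant component in the random-cluster model on $K_n$,
found by Bollob\'as, Grimmett and Janson~\cite{bgj}. The two models
differ at $\la=\lc$ when $\theta>2$. There the random-cluster model is a
mixture of its two phases~\cite{ll}, whereas the loop model is in the
ordered phase with probability tending to $1$.

The limit law was previously known for $\theta=1$, by~\cite{schramm}
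for $u=1$ and by Bj\"ornberg, Kotowski, Lees and Mi{\l}o\'s~\cite{bklm}
for $u<1$. We make use of their results (Theorem~\ref{theta-one} below).
For $\theta\neq1$, the sharp results we know of require $\theta$ to be
an integer. For $u=1$, the free energy was computed by
T\'oth~\cite{toth-bec} and Penrose~\cite{penrose} when $\theta=2$ (see
also~\cite{ak}), and for all integers $\theta\geq2$ by
Bj\"ornberg~\cite{bj2}, who obtained~\eqref{lc} in that case.
Ryan~\cite{ryan} treated spin systems related to $u<1$. The closest
earlier work is that of Bj\"ornberg, Fr\"ohlich and Ueltschi~\cite{bfu},
described in the next subsection. On other graphs, sufficient conditions
for large loops with $\theta\neq1$ are given
in~\cite{akm,poudevigne,klippel}.

\subsection{Relation to the Heisenberg model}

Write $x\leftrightarrow y$ if $(x,0)$ and $(y,0)$ lie on the same loop.
Theorem~\ref{main} gives, for $x\neq y$,
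\[
\PP_\theta(x\leftrightarrow y)\longrightarrow
m^2\,\EE\Big[\sum_iY_i^2\Big]=\frac{m^2}{1+\theta^*}.
\]
For $\theta=2$ and $u=1$, the left side is four times the spin
correlation $\langle S_x^{(3)}S_y^{(3)}\rangle$ of the spin-$\frac12$
Heisenberg ferromagnet~\cite{toth}, and~\eqref{mf} becomes
$m=\tanh(\la m/2)$. Taking $\theta=2$ and $u<1$ gives the anisotropic
model, and taking an integer $\theta\geq3$ and $u=1$ gives the quantum
interchange model.

In these cases certain functions of the loops, such as
$\prod_i\cosh(h\mu_0(\gamma_i))$ for $\theta=2$, have expectations which
can be written as traces. Their limits were computed in~\cite{bfu} and
found to agree with the Poisson--Dirichlet prediction, but convergence
of the law of the loop lengths was left open. Our proof is probabilistic
and does not use the spin systems.

\subsection*{Outline and notation}

Section~\ref{glue-sect} contains the key gluing-lemma, which is the
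source of the Poisson--Dirichlet law. In Section~\ref{links-sect} we
find the density of links by comparison with the random-cluster model.
The two are combined in Section~\ref{large-sect}.

We put $\Theta=\max(\theta,1/\theta)$ and
$(x)_r=x(x-1)\dotsb(x-r+1)$. The constants $c,C>0$ do not depend on $n$,
and `with high probability' means with probability tending to $1$. A
sequence is \emph{exponentially small} if it is $O(e^{-cn})$. The
\emph{graph} of $\om$ consists of $V$ and the edges carrying a link, and
components and isolated vertices refer to this graph. The
Erd\H{o}s--R\'enyi graph is denoted $\cG(n,p)$.

\section{Gluing-lemma}\label{glue-sect}

Adding a link to $\om$ changes $\ell$ by at most $1$, and if its
endpoints lie on different loops then these merge. Consequently, given
the links on all other edges, an edge is empty with
$\PP_\theta$-probability at least $e^{-\Theta\beta}$. Hence
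\be\label{dom}
\text{the graph of $\om$ is stochastically dominated by }
\cG(n,1-e^{-\Theta\beta}).
\ee
In particular, with high probability it has at least
$\frac12e^{-\Theta\la}n$ isolated vertices.

The idea of this section is as follows. A typical $\om$ contains many
copies of every small tree, attached to the rest of the configuration at
a few points. Such trees can rejoin the loops at these points in any
prescribed way. The number of copies hardly changes when one of them is
altered, so we may pick a copy and resample the rejoining. This is in
the spirit of the stochastic stability arguments for spin
glasses~\cite{ac,gg}.

Fix $k\geq2$. Let $\cD$ be the set of perfect matchings of the $2k$
symbols $z_1^\pm,\dotsc,z_k^\pm$ if $u<1$. If $u=1$, let $\cD$ consist
only of those matchings in which each pair has one $+$ and one $-$. For
$P,D\in\cD$, let $\cyc(P,D)$ be the number of cycles in $P\cup D$, a
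common pair counting as a cycle. The number of ways to join $j$ given
pairs of $P$ into one cycle is $(j-1)!$ if $u=1$, and $2^{j-1}(j-1)!$ if
$u<1$. This has two consequences. First,
\be\label{const}
\sum_{D\in\cD}\theta^{\cyc(P,D)}\quad\text{does not depend on }P\in\cD.
\ee
Second, if $D$ has probability proportional to $\theta^{\cyc(P,D)}$, then
the cycles partition the $k$ pairs of $P$ according to the
\emph{Ewens distribution}, which gives a partition $\Pi$ probability
proportional to
\be\label{ewens}
\prod_{B\in\Pi}\theta^*\,(|B|-1)!.
\ee

Now let $W\subseteq V$, and let $\om'$ consist of the links of $\om$
with no endpoint in $W$. Let $z=(z_1,\dotsc,z_k)$ be points of
$(V\sm W)\times\TT$, and consider the loops of $\om'$ in this set. Let
$\hit(z)$ be the number of those which contain some $z_i$, and call the
others \emph{free loops}. Cutting at the $z_i$ divides the loops that
are hit into $k$ \emph{arcs}. Each arc connects two of the ends
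$z_i^\pm$, and this defines a matching $P\in\cD$. The arcs and the free
loops are together called \emph{pieces}.

\begin{lemma}\label{glue}
Fix $k\geq2$. For large $n$ there is a probability measure $\tP$
governing a configuration $\om$, a set $W$ of $3k$ vertices, points
$z_1,\dotsc,z_k\in(V\sm W)\times\TT$ and a matching $D\in\cD$, such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The total variation distance between the law of $\om$ and
$\PP_\theta$ tends to $0$.
\item The links incident with $W$ meet $(V\sm W)\times\TT$ only at
points $z_i$, and their effect is to join the ends $z_i^\pm$ according
to $D$. The loops of $\om$ are the free loops, the cycles of $P\cup D$
(made of arcs and parts of $W\times\TT$), and the circles of the
isolated vertices in $W$.
\item Given $(W,\om')$, the density of $z$ is proportional to
$\theta^{-\hit(z)}$.
\item Given $\cF=\sigma(W,\om',z)$, the probability of $D$ is
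proportional to $\theta^{\cyc(P,D)}$.
\end{enumerate}
\end{lemma}

Thus, up to a small error, the loops are obtained by gluing $k$ arcs
according to an independent Ewens partition.

\begin{proof}
\emph{Step 1: realizing $D$ by a forest.}
A \emph{leg} from a point $z$ to a point $w$ is a path of links whose
interior vertices have no other links. The circle of an interior vertex
is cut at two points, and each of its two intervals connects ends of
opposite signs. A cross also connects ends of opposite signs, and a bar
connects ends of equal signs. Therefore a leg of two crosses, or of two
bars, connects $z^\pm$ to $w^\mp$; we call it \emph{positive}. A leg of
three bars connects $z^\pm$ to $w^\pm$; we call it \emph{negative}. The
times of the links play no role. We use legs of crosses if $u=1$, and
legs of bars if $u<1$.

Let $D\in\cD$. The union of $D$ with the trivial matching, whose pairs
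are $\{z_i^-,z_i^+\}$, consists of cycles. Each cycle can be listed as
$(i_1,s_1),\dotsc,(i_j,s_j)$, with signs $s_r$, in such a way that
\be\label{pairs}
D\text{ pairs }z_{i_r}^{-s_r}\text{ with }z_{i_{r+1}}^{s_{r+1}}
\qquad(r\text{ modulo }j).
\ee
If $u=1$ we take all $s_r=+$. Fix such a listing for each $D$.

A cycle with $j=1$ needs no links. For a cycle with $j\geq2$, take a
vertex, the \emph{hub}, with points $w_1,\dotsc,w_j$ in increasing cyclic
order on its circle. Join $z_{i_r}$ to $w_r$ by a leg of sign $s_r$.
This leg connects $w_r^+$ to $z_{i_r}^{-s_r}$ and $w_r^-$ to
$z_{i_r}^{s_r}$, and the circle of the hub connects $w_r^+$ to
$w_{r+1}^-$. So the ends are joined as in~\eqref{pairs}, and no closed
loop is formed within the hub and legs.

The hubs and the interior vertices of the legs number at most $3k$. Add
$b_D$ isolated vertices to make the number exactly $3k$, and fix a
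labelling of these $3k$ vertices. They induce a forest; let $c_D$ be its
number of components.

For an ordered $3k$-tuple $W$ of distinct vertices, let $\cA_D(W)$ be the
event that the links incident with $W$ form exactly this labelled
structure, with the prescribed cyclic orders at the hubs, and with the
legs starting at arbitrary points of $(V\sm W)\times\TT$. The event
requires $3k-c_D$ links on specified edges inside $W$, and its other
requirements have probability of order $1$. Hence
\be\label{pD}
p_D:=\PP_1(\cA_D(W))\asymp n^{c_D-3k}.
\ee
Under $\PP_1(\,\cdot\mid\cA_D(W))$, the starting points of the legs are
independent and uniform in $(V\sm W)\times\TT$. They are independent of
$\om'$, which is a Poisson process. Here we use that the constraints on
cyclic order involve only links inside $W$.

\emph{Step 2: counting copies.}
Let $(q_D)_{D\in\cD}$ be the probability vector proportional to
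$\theta^{-b_D}$. Define a measure $\QQ$ by choosing $W$ uniformly,
$D$ independently according to $q$, and then $\om$ according to
$\PP_1(\,\cdot\mid\cA_D(W))$. The points $z_i$ belonging to cycles with
$j=1$ are chosen independently and uniformly in $(V\sm W)\times\TT$.
Under $\QQ$ property (b) holds, and given $W$ the variables $\om'$, $z$
and $D$ are independent, with $z$ uniform. The law of $\om$ under $\QQ$
has density
\[
N(\om)=\sum_{D\in\cD}\frac{q_D}{(n)_{3k}\,p_D}\,N_D(\om),\qquad
N_D(\om)=\#\{W:\om\in\cA_D(W)\},
\]
with respect to $\PP_1$. By~\eqref{pD}, the coefficient of $N_D$ is of
order $n^{-c_D}$.

In a tuple counted by $N_D$, every vertex has at most $k$ links. So once
a vertex has been chosen in each of the $c_D$ components, the tuple can
be completed in $O(1)$ ways. It follows that, in any configuration, a
given vertex belongs to $O(n^{c_D-1})$ such tuples. Adding or removing a
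link affects $\cA_D(W)$ only if $W$ contains one of its endpoints, and
thus changes $N$ by $O(1/n)$. Regarding $\om'$ as a configuration on
$K_n$, we conclude that
\be\label{stable}
|N(\om)-N(\om')|\leq C/n\qquad\QQ\text{-almost surely}.
\ee
For the trivial matching, $c_D=3k$ and $N_D$ counts tuples of isolated
vertices. By~\eqref{dom} there is therefore $c>0$ with
$\PP_\theta(N\geq2c)\to1$.

\emph{Step 3: reweighting.}
Define
\[
d\QQ^*=\frac{\theta^{\ell(\om)}}{Z\,N(\om)}\,d\QQ,\qquad
d\QQ^{**}=\frac{\theta^{\ell(\om)}}{Z\,N(\om')}\,
\one\{N(\om')\geq c\}\,d\QQ.
\]
The $\om$-marginal of $\QQ^*$ is the restriction of $\PP_\theta$ to
$\{N>0\}$. By~\eqref{stable}, the density $d\QQ^{**}/d\QQ^*$ is bounded,
and equals $1+O(1/n)$ on $\{N(\om)\geq2c\}$. Let $\tP$ be $\QQ^{**}$
normalized to have mass $1$. Then (a) and (b) hold.

By (b), we have $\ell(\om)=\ell'-\hit(z)+\cyc(P,D)+b_D$, where $\ell'$
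depends only on $(W,\om')$. Given $(W,\om')$, the pair $(z,D)$ thus has
$\tP$-density proportional to
\[
q_D\,\theta^{-\hit(z)+\cyc(P,D)+b_D}\;\propto\;
\theta^{-\hit(z)}\,\theta^{\cyc(P,D)}.
\]
This gives (d), and summing over $D$ using~\eqref{const} gives (c).
\end{proof}

The next lemma shows that, on average, additional links see all the arcs
as a single cluster.

\begin{lemma}\label{average}
Given $\cF$, let $\mathbf e$ be a fixed finite set of additional links
with endpoints in $(V\sm W)\times\TT$, all of them crosses if $u=1$.
Suppose that the multigraph which has the pieces as vertices and
$\mathbf e$ as edges is a forest. Let $\Delta$ be the number of free
loops minus the number of components of this forest that contain no arc.
Then
\[
\tE\big[\theta^{\ell(\om\cup\mathbf e)-\ell(\om)}\mid\cF\big]
=\theta^{-\Delta}.
\]
\end{lemma}

\begin{proof}
Add the links one at a time. Since they form a forest, each of them
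joins two different current pieces. Two closed loops become one closed
loop, a closed loop and an arc become an arc, and two arcs become two
arcs. In the end there are $\Delta$ fewer closed loops, and the arcs
define some matching $P'\in\cD$ which does not depend on $D$. Thus
\[
\ell(\om\cup\mathbf e)-\ell(\om)=-\Delta+\cyc(P',D)-\cyc(P,D),
\]
and the claim follows from Lemma~\ref{glue}(d) and~\eqref{const}.
\end{proof}

\section{The density of links}\label{links-sect}

For an interval $I\subseteq\TT$ of length $|I|>0$, let $\om_I$ be the set
of links with time in $I$. Put
\[
\rho=\theta^{-1}+(1-\theta^{-1})m^2.
\]
The goal of this section is the following result. Along the way we prove
Theorem~\ref{main}(iii).

\begin{proposition}\label{density}
For each interval $I$ we have $|\om_I|/n\to\frac12\la\rho|I|$ in
$\PP_\theta$-probability.
\end{proposition}

\subsection{Comparison with the random-cluster model}

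Let $\kappa(\om)$ be the number of components, and define
\[
Z^\rc=\EE_1[\theta^\kappa],\qquad d\phi=\frac{\theta^\kappa}{Z^\rc}\,d\PP_1.
\]
Under $\phi$, the graph of $\om$ is the random-cluster model with
parameters $p=1-e^{-\beta}$ and $q=\theta$. Given $|\om|$, the times of
the links are independent and uniform. Differentiating the Poisson
weights gives
\be\label{deriv}
\frac{d}{d\beta}\log Z^\rc
=|E|\,\phi\big[\theta^{\kappa(\om\cup\{e\})-\kappa(\om)}-1\big],
\ee
where $e$ is an independent uniform link. This is $O(n^2)$. So in the
next theorem it makes no difference whether $p=\la/n$ or
$p=1-e^{-\la/n}$, and the limit is continuous in $\la$.

\begin{theorem}[\cite{bgj}; see also {\cite[Chapter~10]{grimmett}}]
\label{bgj-thm}
For all $\theta,\la>0$,
\[
\frac1n\log Z^\rc\to f(\la)
=\frac{g(m)}{2\theta}-\frac{\theta-1}{2\theta}\la+\log\theta,
\]
where
$g(x)=-(\theta-1)(2-x)\log(1-x)-(2+(\theta-1)x)\log(1+(\theta-1)x)$.
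\end{theorem}

For $\la>\lc$, equation~\eqref{mf} expresses $\la$ as a function of $m$,
and differentiation shows that $g'(m)=(\theta-1)m^2\,d\la/dm$. Hence
\be\label{fprime}
f'(\la)=\tfrac12(\rho-1)
\ee
for $\la\neq\lc$. If $\theta\leq2$ then $m$ is continuous,
so~\eqref{fprime} also holds at $\lc$.

The following lemma rests on Schramm's bound for the probability of
splitting off a short cycle~\cite[Lemma~2.1]{schramm}. Similar
comparisons of cycles with components appear in~\cite{bd,berestycki}.

\begin{lemma}\label{compare}
We have $\ell\geq\kappa$, and $\EE_1[e^{s(\ell-\kappa)}]=e^{O(\sqrt n)}$
for each $s>0$. Consequently $\log Z=\log Z^\rc+o(n)$, and any sequence
of events which is exponentially small under $\phi$ is exponentially
small under $\PP_\theta$.
\end{lemma}

\begin{proof}
Every component contains a loop, so $\ell\geq\kappa$. Let
$K=\lceil\sqrt n\rceil$. Call a loop \emph{small} if it has fewer than $K$
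points at time $0$, and \emph{bad} if it is small and is not the only
loop in its component. Then $\ell-\kappa$ is at most $n/K$ plus the
number of bad loops.

Add the links of $\om$ in the order of their times in $[0,1)$. When a
link is added at time $t$ there are no later links, so each loop visits
the same vertices at time $t$ as at time $0$. The new link merges two
loops, splits one loop, or rearranges one loop without changing the
underlying set. A merged loop can be bad only if one of its two parts
was bad, and loops not touched by the link keep their status. So the
number of bad loops increases only at a split which produces a small
loop, and then by at most $2$.

For such a split, the endpoints of the link must be within distance $K$
in the cyclic list of visits of one loop to time $t$. Given $|\om|$ and
the earlier links, this has probability at most $2K/(n-1)$. Since $|\om|$
is Poisson with mean $\la(n-1)/2$,
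\[
\EE_1[e^{s(\ell-\kappa)}]\leq\exp\big(sn/K+\la K(e^{2s}-1)\big).
\]

Both $\theta^\ell$ and $\theta^\kappa$ are at most
$\Theta^{n+\ell-\kappa}$. By Markov's inequality with $s$ large, the
event $\{\ell-\kappa>\eps n\}$ therefore contributes $O(e^{-Mn})$ to $Z$
and to $Z^\rc$, for all $\eps,M>0$. Off this event the two weights agree
up to a factor $\Theta^{\eps n}$. The empty configuration shows that
$Z,Z^\rc\geq\theta^ne^{-\la n/2}$, and the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{density} when $\theta\leq2$ or
$\la\neq\lc$]
For real $s$, weighting $\PP_1$ by $e^{s|\om|}$ multiplies the total mass
by $e^{\beta|E|(e^s-1)}$ and replaces $\la$ by $\la e^s$. Thus
\be\label{mgf}
\lim_{n\to\infty}\frac1n\log\phi\big[e^{s|\om|}\big]
=\tfrac12\la(e^s-1)+f(\la e^s)-f(\la).
\ee
By~\eqref{fprime} this is $\frac12\la\rho s+o(s)$ as $s\to0$. Chernoff's
bound shows that $\phi(\,\big||\om|/n-\frac12\la\rho\big|>\eps)$ is
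exponentially small for each $\eps>0$. Given $|\om|$, the variable
$|\om_I|$ is binomial, so the corresponding deviations of $|\om_I|$ are
exponentially small too. Now apply Lemma~\ref{compare}.
\end{proof}

\subsection{The subcritical phase and the first-order point}

When $\theta>2$ and $\la=\lc$, the two phases have the same free energy,
and we need estimates which are accurate up to constant factors.
Throughout this subsection we assume that $\theta>1$ and $\la<\theta$,
unless stated otherwise. Put $\sigma=\la/\theta$ and fix $\delta>0$ so
small that
\be\label{eta}
\eta:=\sigma e^{1-\sigma+\theta\la\delta}<1.
\ee
Let $X$ be the number of vertices in components of size larger than
$\delta n$.

For $j\leq n$, consider the model on $K_j$ with the same $\beta=\la/n$.
Let $Z_j$ and $Z_j^\rc$ be its partition functions. Let $w_j$ be the
contribution to $Z_j$ from connected configurations, and $S_j$ the
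contribution from those whose components all have size at most
$\delta n$. Define
\begin{align*}
U_j&=\theta^j\exp\big(-\tfrac12(1-\theta^{-1})\beta j^2\big),\\
\Phi(\la,x)&=H(x)+x\log(1-e^{-\la x})-\la x(1-x)\\
&\qquad+(1-x)\log\theta-\tfrac12\la(1-\theta^{-1})(1-x)^2,
\end{align*}
where $H(x)=-x\log x-(1-x)\log(1-x)$. Note that $U_n=e^{n\Phi(\la,0)}$.
The bound~\eqref{big} below follows the approach of Biskup, Chayes and
Smith~\cite{bcs}, which was applied to the random-cluster model
in~\cite{mayes}.

\begin{lemma}\label{bounds}
Uniformly in $j\leq n$,
\begin{align}
w_j&\leq\theta j^{j-2}\beta^{j-1}e^{(\theta-1)\beta j^2/2}
\qquad(j\geq1),\label{wj}\\
Z_j&\geq Z_j^\rc\geq U_j,\qquad S_j\leq CU_j,\label{UU}\\
\EE_1[\theta^\kappa;X=j]&\leq n^{C}e^{n\Phi(\la,j/n)}
\qquad(j>\delta n).\label{big}
\end{align}
\end{lemma}

\begin{proof}
A spanning tree of links produces one loop, and every further link adds
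at most one. Summing over spanning trees with the Mecke formula
\cite[Chapter~4]{lp} and Cayley's formula bounds $w_j$ by
$\theta j^{j-2}\beta^{j-1}$ times the expectation of $\theta^{|\om|}$ on
$K_j$. This gives~\eqref{wj}. The lower bound in~\eqref{UU} follows by
integrating~\eqref{deriv}, whose right side is at least
$-\binom j2(1-\theta^{-1})$ on $K_j$.

To bound $S_j$ for $j\geq1$, put $s=\beta j/\theta\leq\sigma$ and
$y=se^{-s}/\beta$, and let $a_i=w_ie^{\beta i^2/2}y^i/i!$ for
$1\leq i\leq\delta n$. Summing over the partition into components gives
\[
S_j=j!\,e^{-\beta j^2/2}\,y^{-j}\,e^{\sum_ia_i}\;
\PP\Big(\sum_ii\xi_i=j\Big),
\]
where the $\xi_i$ are independent Poisson variables with means $a_i$.
Since $a_1\geq j/e$, the last probability is at most
$\max_r\PP(\xi_1=r)\leq Cj^{-1/2}$. We use~\eqref{wj}, the identity
$\sum_{i\geq1}i^{i-2}(se^{-s})^i/i!=s-s^2/2$, and the inequalities
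$e^v\leq1+ve^v$ and $i^i/i!\leq e^i$, to get
\[
\sum_ia_i\leq\frac\theta\beta\sum_{i\leq\delta n}
\frac{i^{i-2}}{i!}(se^{-s})^ie^{\theta\beta i^2/2}
\leq j-\frac{\beta j^2}{2\theta}+\frac{\theta^2}2\sum_{i\geq1}\eta^i.
\]
As $y^{-j}=\theta^jj^{-j}e^{\beta j^2/\theta}$, Stirling's formula gives
$S_j\leq CU_j$.

For~\eqref{big}, let $R$ be a set of vertices of $\cG(j,p)$, where
$p=1-e^{-\beta}$. Exploring outwards from $R$ shows that the set of
vertices connected to $R$ has the same law as the set of vertices with a
path to $R$ in the random directed graph with independent edges of
probability $p$. In the latter graph, all vertices can reach $R$ only if
each vertex outside $R$ has an outgoing edge. This has probability at
most $(1-e^{-\beta j})^{j-|R|}$. Summing over $R$ with
$|R|\leq1/\delta$, we see that for $j>\delta n$ the graph $\cG(j,p)$ has
at most $1/\delta$ components with probability at most
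$n^C(1-e^{-\beta j})^j$. Therefore
\[
\EE_1[\theta^\kappa;X=j]\leq\binom nj\theta^{1/\delta}n^C
(1-e^{-\beta j})^je^{-\beta j(n-j)}S_{n-j},
\]
and~\eqref{big} follows from~\eqref{UU} and $\binom nj\leq e^{nH(j/n)}$.
\end{proof}

\begin{lemma}\label{Phi}
Let $\theta>1$. If $\la<\lc$, then $\Phi(\la,x)<\Phi(\la,0)$ for all
$x\in(0,1]$. If $\theta>2$ and $\la=\lc$, the same holds for $x\neq m$,
while $\Phi(\lc,m)=\Phi(\lc,0)$ and
$\partial_\la\Phi(\lc,m)=\frac12(\rho-1)$.
\end{lemma}

\begin{proof}
Let $\la\leq\theta$ and $0<x<1$. Then $a=\la x/(e^{\la x}-1)$ and
$b=\la(1-x)/\theta$ lie in $(0,1)$, and
$\partial_x\Phi=(\log b-b)-(\log a-a)$. So $\partial_x\Phi$ has the sign
of $b-a$, which is the sign of $-h(x)$, where
\[
h(x)=\log\frac{1+(\theta-1)x}{1-x}-\la x,\qquad
h'(x)=\frac{\theta}{(1+(\theta-1)x)(1-x)}-\la.
\]
If $\theta\leq2$ and $\la=\lc=\theta$, then $h'>0$, so $\Phi$ is
decreasing in $x$.

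If $\theta>2$ and $\la=\lc$, then $h$ vanishes at $0$, $m/2$ and $m$.
Since $h'$ has at most two zeros and $h'(0)>0$, the function $\Phi$
decreases on $(0,m/2)$, increases on $(m/2,m)$ and decreases on $(m,1)$.
We have $1-m=(\theta-1)^{-1}$, $\la m=2\log(\theta-1)$ and
$1-e^{-\la m}=m\theta/(\theta-1)$. Substituting these values,
\[
\Phi(\lc,m)-\Phi(\lc,0)
=\Big[(1-2m)-2(1-m)+(2-m)\frac{\theta-1}\theta\Big]\log(\theta-1)=0.
\]

Finally,
\[
\partial_\la\Phi(\la,x)=\frac{x^2}{e^{\la x}-1}-x(1-x)
-\tfrac12(1-\theta^{-1})(1-x)^2.
\]
At $(\lc,m)$ this equals $\frac12(\rho-1)$, by~\eqref{mf}. Using
$v/(e^v-1)\geq1-v/2$ we also get, for $\la\leq\theta$ and $x\in(0,1]$,
\[
\partial_\la\big[\Phi(\la,x)-\Phi(\la,0)\big]
\geq x\Big(\frac1\la-\frac1\theta\Big)+\frac{x^2}{2\theta}>0.
\]
The claim for $\la<\lc$ thus follows from the case $\la=\lc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(iii)}]
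It suffices to bound the components. If $\theta\leq1$ and
$\la<\lc=\theta$, the random graph in~\eqref{dom} is subcritical, so its
components have size $O(\log n)$ with high probability.

Let $\theta>1$. By~\eqref{UU}, \eqref{big} and Lemma~\ref{Phi}, the event
$\{X>0\}$ is exponentially small under $\phi$, and hence under
$\PP_\theta$. By~\eqref{wj} and~\eqref{UU}, the probability that $X=0$ and
some component has size $i\leq\delta n$ is at most
\[
\binom niw_i\,e^{-\beta i(n-i)}\,\frac{CU_{n-i}}{U_n}
\leq Cn\,(\sigma e^{1-\sigma})^ie^{\theta\beta i^2}\leq Cn\eta^i.
\]
Now sum over $i\geq C'\log n$, with $C'$ large.
\end{proof}

We next quote two results on the unweighted model. In both of them
$n\beta$ may be changed by $O(1/n)$, since this changes $\PP_1$ by $o(1)$
in total variation.

\begin{theorem}\label{theta-one}
Let $\theta=1$, $u\in[0,1]$ and $\la>1$, so that $m$ is the positive
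solution of $1-m=e^{-\la m}$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \textup{(\cite{schramm} for $u=1$, \cite{bklm} for $u<1$.)} The
numbers $\mu_0(\gamma)$, in decreasing order, converge in distribution to
$(mY_i)_{i\geq1}$, where $(Y_i)$ has law $\PD(\theta^*)$.
\item \textup{(See~\cite{pittel}.)} If $C_1$ is the size of the largest
component, then $(C_1-mn)/\sqrt n$ is tight. All other components have
size $O(\log n)$ with high probability.
\end{enumerate}
\end{theorem}

Since all $Y_i$ are positive, the number of loops in the giant component
tends to infinity in probability. This is what selects the ordered phase
at the first-order point.

\begin{lemma}\label{select}
If $\theta>2$ and $\la=\lc$, then $Z/U_n\to\infty$, and hence
$\PP_\theta(X=0)\to0$.
\end{lemma}

\begin{proof}
As in the colouring argument of~\cite{bgj}, we compare with the
unweighted model on fewer vertices. Put $\alpha=m+(1-m)/\theta$ and
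$n'=\lfloor\alpha n\rfloor$. By~\eqref{mf} we have
$1-m/\alpha=e^{-\la m}$. So the unweighted model on $K_{n'}$, with rate
$\beta$, is supercritical and its giant component has density $m/\alpha$.
By Theorem~\ref{theta-one}(b) there is $M$ such that, with probability at
least $1/2$, the size of this component lies in
$\Lambda=\{j:|j-mn|\leq M\sqrt n\}$. Consider
\[
T=\sum_{j\in\Lambda}\binom{n'}jw_j\,e^{-\beta j(n'-j)}.
\]
This is the expectation, in the unweighted model on $K_{n'}$, of the sum
of $\theta^{\#\mathrm{loops}}$ over the components with size in $\Lambda$.
Hence $T\to\infty$.

A configuration on $K_n$ has at most $2/m$ components with size in
$\Lambda$. By~\eqref{UU},
\[
Z\geq\frac m2\sum_{j\in\Lambda}\binom njw_j\,e^{-\beta j(n-j)}U_{n-j}.
\]
By Stirling's formula, the ratio of the $j$th term here to the $j$th term
of $T$ is at least $ce^{n\psi(j/n)}$, where
\begin{align*}
\psi(x)&=H(x)-\alpha H(x/\alpha)-\la(1-\alpha)x\\
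&\qquad+(1-x)\log\theta-\tfrac12\la(1-\theta^{-1})(1-x)^2.
\end{align*}
The identity $1-m/\alpha=e^{-\la m}$ gives $\psi(m)=\Phi(\la,m)$, which
equals $\Phi(\la,0)$ by Lemma~\ref{Phi}. Moreover
\[
\psi'(m)=\log\frac{1-m}{\theta(\alpha-m)}-\la(1-\alpha)
+\la(1-\theta^{-1})(1-m)=0.
\]
Thus $n\psi(j/n)=\log U_n+O(1)$ for $j\in\Lambda$, and $Z\geq cTU_n$.
Finally, $\PP_\theta(X=0)=S_n/Z\leq CU_n/Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{density} when $\theta>2$ and
$\la=\lc$]
Take $\delta<m$ satisfying~\eqref{eta}, which then also holds in a
neighbourhood of $\lc$. Let
$\Psi(\la')=\max_{\delta\leq x\leq1}\Phi(\la',x)$. By Lemma~\ref{Phi}, the
maximum at $\la'=\lc$ is attained only at $x=m$. So $\Psi$ is
differentiable at $\lc$, with derivative $\frac12(\rho-1)$, and
$Z^\rc\geq U_n=e^{n\Psi(\lc)}$. Arguing as for~\eqref{mgf} and
using~\eqref{big}, we find for small $|s|$ that
\begin{align*}
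\limsup_{n\to\infty}\frac1n\log\phi\big[e^{s|\om|};X>0\big]
&\leq\tfrac12\la(e^s-1)+\Psi(\la e^s)-\Psi(\la)\\
&=\tfrac12\la\rho s+o(s).
\end{align*}
As before, the event that $X>0$ and
$\big||\om_I|/n-\frac12\la\rho|I|\big|>\eps$ is exponentially small under
$\phi$, and hence under $\PP_\theta$. Lemma~\ref{select} completes the
proof.
\end{proof}

\section{Large loops}\label{large-sect}

Choose $k=k_n\to\infty$, with $k_n=o(n)$, so slowly that
Lemma~\ref{glue}(a) still holds. It suffices to prove
Theorem~\ref{main}(i) and (ii) under $\tP$. In this section, limits of
random variables are in $\tP$-probability unless stated otherwise. Let
$J_1,\dotsc,J_k$ be the arcs and let $A$ be their union. We show that the
loops divide $A$ in Poisson--Dirichlet proportions, and then identify the
size of $A$ from the density of links.

\subsection{Arcs and blocks}

Let $J$ be a loop of $\om$, a piece, or the set $A$. The step function
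$t\mapsto\mu_t(J)$ jumps by at most $2/n$ at the time of a link. It has
no other jumps, except by $1/n$ at the two ends of an arc. Apply
Proposition~\ref{density} to finitely many intervals covering $\TT$. We
obtain a constant $C$ such that, for each fixed $h>0$, with high
probability
\be\label{reg}
|\mu_t(J)-\mu_s(J)|\leq Ch\quad
\text{for all such $J$ and all $s,t$ with }|t-s|\leq h.
\ee

\begin{lemma}\label{pieces}
We have $\eps_n:=\max_J\sup_t\mu_t(J)\to0$, where the maximum is over all
pieces.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and condition on $(W,\om')$. Divide each loop of $\om'$ of
length at least $\eps n$ into segments with lengths in
$[\eps n,2\eps n)$. There are at most $1/\eps$ segments. By
Lemma~\ref{glue}(c), the conditional density of each $z_i$ given the
others is at least $1/\Theta$ times the uniform density. So every segment
contains some $z_i$, except with probability at most
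$\eps^{-1}(1-\eps/\Theta)^k\to0$. In that case all pieces have length at
most $4\eps n$. By~\eqref{reg}, with high probability
$\mu_t(J)\leq4\eps/h+Ch$ for all $t$ and all pieces $J$. Since $\eps$ and
$h$ are arbitrary, the lemma follows.
\end{proof}

By Lemma~\ref{glue}(d), the loops of $\om$ partition the labels
$\{1,\dotsc,k\}$ of the arcs according to~\eqref{ewens}, independently of
$\cF$. Let $B_1,B_2,\dotsc$ be the blocks in order of decreasing size,
with ties broken uniformly at random, and let $\Gamma_i$ be the loop
corresponding to $B_i$. Both lists are continued by empty sets. It is
classical (see~\cite{pitman}) that, as $k\to\infty$,
\be\label{kingman}
(|B_i|/k)_{i\geq1}\longrightarrow(Y_i)_{i\geq1}\sim\PD(\theta^*)
\quad\text{in distribution}.
\ee
Every loop $\gamma$ other than the $\Gamma_i$ has
$\sup_t\mu_t(\gamma)\leq\eps_n+1/n$.

\begin{lemma}\label{blocks}
We have
$\max_i\sup_t\big|\mu_t(\Gamma_i)-\mu_t(A)|B_i|/k\big|\to0$.
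\end{lemma}

\begin{proof}
Fix $t$ and put $x_j=\mu_t(J_j)$. Given $\cF$ and the block sizes, $B_i$
is a uniform subset of $\{1,\dotsc,k\}$ of its size. Hence
$\sum_{j\in B_i}x_j$ has mean $\mu_t(A)|B_i|/k$, and by negative
correlation its variance is at most $(|B_i|/k)\sum_jx_j^2$. These
variances add up to at most $\sum_jx_j^2\leq\eps_n$. Also,
$\mu_t(\Gamma_i)$ differs from $\sum_{j\in B_i}x_j$ by at most $3k/n$.
Chebyshev's inequality gives the claim for fixed $t$, and~\eqref{reg}
makes it uniform in $t$.
\end{proof}

\begin{proposition}\label{mass}
We have $\sup_t|\mu_t(A)-m|\to0$.
\end{proposition}

\begin{proof}
Suppose first that $\theta\neq1$. Fix an interval $I$ and $r\geq1$. Let
$\mathbf e$ consist of $r$ independent links, uniform on $E\times I$,
each a cross with probability $u$. The Mecke formula gives
\be\label{mecke}
\frac{\EE_\theta[(|\om_I|)_r]}{(\beta|E||I|)^r}
=\EE_\theta\big[\theta^{\ell(\om\cup\mathbf e)-\ell(\om)}\big].
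\ee
The integrand on the right is at most $\Theta^r$, so all moments of
$|\om_I|/n$ are bounded. By Proposition~\ref{density}, the left side
converges to $\rho^r$.

On the right side we may replace $\EE_\theta$ by $\tE$, with error
$o(1)$. By Lemma~\ref{pieces}, with high probability the $2r$ endpoints
of $\mathbf e$ avoid $W$ and lie in distinct pieces. Then
Lemma~\ref{average} applies, and $\Delta$ is the number of links in
$\mathbf e$ which do not have both endpoints in $A$. Given $\cF$, each
link independently has both endpoints in $A$ with probability
$M_I+O(1/n)$, where
\[
M_I=\frac1{|I|}\int_I\mu_t(A)^2\,dt.
\]
We conclude that
\[
\tE\big[(\theta^{-1}+(1-\theta^{-1})M_I)^r\big]\to\rho^r.
\]
The cases $r=1$ and $r=2$ show that $M_I\to m^2$. This holds for every
$I$, so the claim follows from~\eqref{reg}.

Now let $\theta=1$ and fix $t$. The numbers $\mu_t(\gamma)$, in
decreasing order, converge in distribution to $(mY_i)$. For $\la>1$ this
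is Theorem~\ref{theta-one}(a) together with invariance under rotations of
$\TT$. For $\la\leq1$ it holds because all components have size $o(n)$.
On the other hand, suppose that $\mu_t(A)$ converges in distribution to
$M$ along a subsequence. Lemma~\ref{blocks} and~\eqref{kingman} show that
the limit is then $(MY_i)$, with $M$ independent of $(Y_i)$. Summing over
$i$ gives $M=m$ almost surely. Uniformity in $t$ again follows
from~\eqref{reg}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Part (iii) was proved in Section~\ref{links-sect}.

For (i), put $x_\gamma=m|B_i|/k$ if $\gamma=\Gamma_i$, and $x_\gamma=0$
for all other loops. By Lemmas~\ref{pieces} and~\ref{blocks} and
Proposition~\ref{mass},
\[
\max_\gamma\sup_t|\mu_t(\gamma)-x_\gamma|\to0.
\]
Integrating over $t$ gives $\max_\gamma\big||\gamma|/n-x_\gamma\big|\to0$.
Decreasing rearrangement is a contraction in the supremum norm, so both
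assertions of (i) follow, using~\eqref{kingman}.

For (ii), symmetry allows us to take the given point uniformly at
random. Since $\sum_iY_i=1$, part (i) implies that
$\limsup_n\PP_\theta(L\leq K)\leq1-m$ for each $K$. For the lower bound we
count tree components, starting with isolated vertices.

Let $v$ be a uniform vertex, let $\iota_n$ be the probability that it is
isolated, and put $b=(1-m)/\theta$. Let $\mathbf e$ consist of $d$
independent uniform links incident with $v$, each a cross with
probability $u$. By the Mecke formula,
\[
\PP_\theta(v\text{ has }d\text{ links})=\frac{(\beta(n-1))^d}{d!}\,
\EE_\theta\big[\one\{v\text{ is isolated}\}\,
\theta^{\ell(\om\cup\mathbf e)-\ell(\om)}\big].
\]
Pass to $\tP$ again. With high probability $v\notin W$ and no $z_i$ lies
on the circle of $v$. Then $v$ is isolated in $\om$ if and only if it is
isolated in $\om'$, in which case its circle is a free loop. With high
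probability the other endpoints of $\mathbf e$ lie in distinct pieces. If
$i$ of them lie in $A$, Lemma~\ref{average} applies with
$\Delta=d-i+\one\{i\geq1\}$. Since $|A|/n\to m$,
\[
\PP_\theta(v\text{ has }d\text{ links})=\iota_n\frac{\la^d}{d!}
\big(\theta^{-1}(m+b)^d+(1-\theta^{-1})b^d\big)+o(1).
\]
The left side is at most $(\Theta\la)^d/d!$, so we may sum over $d$.
Using~\eqref{mf},
\[
1=\iota_n\,e^{\la b}\,\frac{e^{\la m}+\theta-1}\theta+o(1)
=\frac{\iota_n\,e^{\la b}}{1-m}+o(1).
\]
Thus $\iota_n\to(1-m)e^{-s}$, where $s=\la b$. We have $s\leq1$. Indeed,
if $m=0$ then $\la\leq\lc\leq\theta$, and if $m>0$ then~\eqref{mf} gives
$s=\la m/(e^{\la m}-1)$.

A component with $j$ vertices and $j-1$ links carries a single loop, of
length $j$. By the Mecke formula, $v$ lies in such a component with
probability
\[
\binom{n-1}{j-1}j^{j-2}\Big(\frac\beta\theta\Big)^{j-1}
\PP_\theta(1,\dotsc,j\text{ are isolated}).
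\]
By exchangeability and Jensen's inequality, the last factor is at least
$\iota_n^j-o(1)$. Hence
\[
\liminf_{n\to\infty}\PP_\theta(L\leq K)\geq
\frac\theta\la\sum_{j=1}^K\frac{j^{j-1}}{j!}(se^{-s})^j.
\]
For $s\leq1$ the full series has sum $s$, so the right side tends to
$\theta s/\la=1-m$ as $K\to\infty$.\qed

\begin{remark}
Lemma~\ref{compare} and Theorem~\ref{bgj-thm} also give the free energy:
$n^{-1}\log Z\to f(\la)$ for every $\theta>0$, whatever the value of $u$.
At the continuous transition, that is for $\theta\leq2$ and $\la=\theta$,
Theorem~\ref{main} shows that the longest loop has length $o(n)$. We do
not determine its exact order.
\end{remark}

\end{document}
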